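\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem*{main}{Main Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\bq}{\mathbf q}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Z}{\mathcal Z}
\title{The sharp sum-product exponent in fields not of prime order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

Consider a finite set $A$ in a field $F$, with sumset and product set
$$A+A=\{a+b: a,b\in A\},\qquad AA=\{ab: a,b\in A\}.$$
One of these should be much larger than $A$ unless $A$ essentially sits in a dilate of a subfield. The question is how much larger.

After the work of Bourgain, Katz and Tao [BKT] and of Garaev [G] in prime fields, Katz and Shen [KS] showed that in any finite field
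$$\max(|A+A|,|AA|)\gtrapprox |A|^{49/48},$$
provided that every $A'\subset A$ with $|A'|\ge |A|^{47/48}$ which lies in an affine image of a subfield $G$ has $|A'|\le |G|^{1/2}$. Li and Roche-Newton [LR] obtained the exponent $12/11$ under a related hypothesis. In $\mathbb F_q((t))$, Bloom and Jones [BJ] obtained $6/5$, with a constant depending on $q$. More is known for sets smaller than the characteristic $p$, where extension fields play no role. For instance, Mohammadi and Stevens [MS] have $5/4$ for $|A|\lesssim p^{1/2}$. Lewko [L] has $49/38$ for $|A|\le p^{1/3}$, as a consequence of his Szemer\'edi--Trotter theorem (see also [MX]). Over the reals, Solymosi [S] proved $4/3$, which has since been raised slightly [JS].

In this paper we show that for fields in general the answer is exactly $4/3$.

\begin{main}
For every $\epsilon>0$ there is a constant $C$ with the following property. Let $F$ be any field, and let $A\subset F$ be a finite set with $|A|\ge C$ and
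$$\max(|A+A|,|AA|)\le |A|^{\frac43-\epsilon}.$$
Then there are a subfield $G\subset F$ with $|G|\le |A|^C$ and an element $c\in F$ such that
$$|A\setminus cG|\le |A|^{2/3}.$$
\end{main}

The exponent $4/3$ cannot be increased, in any positive characteristic. Indeed, take $t\notin\mathbb F_q$, take $S\subset \mathbb F_q$ with $|S|=\lceil q^{1/2}\rceil$, and put
$$A=\{g(t+s): g\in\mathbb F_q^*,\ s\in S\}.$$
Then $|A|=(q-1)|S|$, while $|A+A|\le q^2$ and $|AA|\le q|S|^2$. Both are $\lesssim |A|^{4/3}$. Let $F=\mathbb F_{q^\ell}$ with $\ell$ a large prime. Every subfield with at most $|A|^C$ elements lies in $\mathbb F_q$, so its affine images contain only $\lesssim|A|^{2/3}$ elements of $A$. This set also satisfies the hypothesis of [KS].

Thus the theorem of [KS] holds with the optimal exponent $4/3-\epsilon$ once $|G|^{1/2}$ is replaced by a smaller power of $|G|$, depending on $\epsilon$. We do not know whether the power $1/2$ can be kept, and our theorem says nothing when $|F|\le|A|^C$. Nor do we claim that $4/3$ is optimal in prime fields. In function fields the constant $C$ disappears from the statement: every finite $A\subset\mathbb F_q((t))$ with $|A|\ge 2q$ satisfies
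$$\max(|A+A|,|AA|)\ge c_\epsilon|A|^{\frac43-\epsilon}$$
with $c_\epsilon>0$ independent of $q$, and by the example this is best possible.

We follow Solymosi in adding points of $A\times A$ on popular lines through the origin. In place of the ordering of the reals we use the Fourier transform, which produces a point-line configuration violating the Szemer\'edi--Trotter bound. Such configurations exist when there are subfields. Our main step, Proposition 2.4, shows that many Frobenius conjugates of their slopes are then rational functions of bounded degree in a bounded number of parameters. The small sumset passes this property on to $A$, and the small product set turns it into a subfield.

\section{Preliminaries}

Until the proof of the Main Theorem, $F$ is a finite field with $Q$ elements and characteristic $p$, and $0<\epsilon\le 1/3$. The notation $X\lesssim Y$ allows a constant factor, and $X\lessapprox Y$ allows a constant times a power of $\log N$, where $N$ will be $|A|$. The constants and the power may depend on $\epsilon$ and on the integers $D,J$ below, but never on $F$ or $A$.

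The first lemma is Pl\"unnecke's inequality, see [TV]. We use it for both sums and products.

\begin{lemma}
If $A$ is a finite subset of an abelian group and $|A+A|\le K|A|$, then the $m$-fold sumset of $A$ has at most $K^m|A|$ elements.
\end{lemma}

Let $\bq=(q_1<\dots<q_J)$ be a list of powers of $p$. We call $X\subset F$ \emph{$(D,\bq)$-rational} if there are polynomials $f_t,g_t$ $(1\le t\le J)$ over $F$, in $D$ variables and of degree at most $D$, such that for each $x\in X$ there is $v=v(x)\in F^D$ with
$$g_t(v)\neq0,\qquad x^{q_t}=f_t(v)/g_t(v)\qquad(1\le t\le J).$$
This has content when $J$ is much larger than $D$. A subfield $G$ is $(1,\bq)$-rational for $\bq=(|G|,|G|^2,\dots,|G|^J)$.

The next lemma is a version, with several summands, of the familiar fact that $|A+xA|=|A|^2$ unless $x\in\frac{A-A}{A-A}$.

\begin{lemma}
Let $A\subset F^*$ with $|A+A|\le K|A|$, and suppose $T^m>K^m|A|$. If $X$ is $(D,\bq)$-rational, then $A_X=\{a\in A: |aX\cap A|\ge T\}$ is $(2mD,\bq)$-rational.
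\end{lemma}

\begin{proof}
Consider lists $a_1,\dots,a_n\in A_X$ for which the sums $\sum a_ix_i$, with $x_i\in X$ and $a_ix_i\in A$, are all distinct. By Lemma 1.1 we have $n<m$. Fix a list that cannot be extended. Then every $a\in A_X$ has the form
$$a=\frac{\sum_i a_i(x_i'-x_i)}{x-x'},\qquad x,x',x_i,x_i'\in X,\quad x\ne x'.$$
Raise this to the power $q_t$, substitute the parametrizations of these $2n+2$ elements, and clear denominators.
\end{proof}

\begin{lemma}
Given positive integers $D$ and $m_0$, there are $J$ and $c>0$ such that the following holds. Let $X\subset F^*$ be nonempty and $(D,\bq)$-rational, with $\bq$ of length $J$. Suppose that for every $m$ its $m$-fold product set has at most $K^mN$ elements, where $N\ge1$. Then a dilate of some subfield $G$ with $|G|\le q_J$ contains at least $c|X|/(KN^{1/m_0})$ elements of $X$.
\end{lemma}

\begin{proof}
Put $D_1=\binom{2D}{D}$ and take $J>D_1^{2(m_0+D)D}$. If no $c$ works, take counterexamples with $c\to0$ and pass to an ultraproduct. Let $\Omega$ be the ultraproduct of the algebraic closures of the fields. The functions $\rho_t=f_t/g_t$ define a rational map $\rho:\mathbb A^D\to\mathbb G_m^J$ over $\Omega$.

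Call a set of tuples from $X$ negligible if its proportion tends to zero along the ultrafilter. Choose an irreducible variety $W\subset\mathbb A^D$ over $\Omega$, of least dimension, such that $X'=\{x\in X:v(x)\in W\}$ is not negligible. By induction on $m$, each proper subvariety of $W^m$ contains only a negligible set of tuples from $X'$.

We begin with a stabilizer argument of a standard kind. Let $v_0,v_1,\dots$ be independent generic points of $W$ over $\Omega$, and put $a_i=\rho(v_i)$. Let $V_m\subset\mathbb G_m^J$ be the locus of $a_1\cdots a_m$ over $\Omega$. For a finite set $I$ of positive integers put
$$b_I=\prod_{i\in I}a_i,\qquad \pi_I=a_0b_I,$$
and let $Y_I$ be the locus of $a_0$ over the algebraic closure of $\Omega(\pi_I)$. If $I\subset I'$, then adjoining the independent points $a_i$, $i\in I'\setminus I$, does not change this locus, so $Y_I\subset Y_{I'}$.

The dimension of $Y_I$ depends only on $|I|$ and is at most $D$. So for some $m\in[m_0,m_0+D]$ it is the same for $|I|=m$ and $|I|=m+1$. It follows that all the $Y_I$ with $|I|=m$ are equal to one variety $Y$.

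Take disjoint $I,I'$ of size $m$. The condition $\pi_I/y\in V_m$ holds for $y=a_0$, and hence on all of $Y$. In other words $b_Ia_0Y^{-1}\subset V_m$. But $a_0Y^{-1}$ is defined over the algebraic closure of $\Omega(a_0,b_{I'})$, over which $b_I$ is generic in $V_m$. So $a_0Y^{-1}$ lies in the stabilizer of $V_m$. Therefore $Y$ lies in a coset of a subtorus of dimension at most $mD$.

Let $E_0$ be the algebraic closure of $\Omega(\pi_I)$ and let $E=E_0(v_0)$. We have shown that the $J$ elements $\rho_t(v_0)$ generate a subgroup of $E^*/E_0^*$ of rank at most $mD$. Every element of $E\setminus E_0$ has nonzero order at some discrete valuation trivial on $E_0$. Hence some $mD$ or fewer such valuations separate this subgroup.

Each $\rho_t(v_0)$ is a ratio of two elements of one $E_0$-vector space of dimension at most $D_1$, and a valuation takes at most $D_1$ values on the nonzero elements of that space. By the choice of $J$, there are $s<t$ with $\rho_s(v_0)/\rho_t(v_0)\in E_0$.

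This ratio is thus a root of a nonzero polynomial with coefficients in $\Omega[\pi_I]$. By symmetry the same holds for each of the $m+1$ factors of $\pi_I$. Now specialize to tuples $(x_0,\dots,x_m)$ from $X'$. Outside a negligible set, the product $x_0\cdots x_m$ determines every $x_i^{q_s-q_t}$ up to boundedly many choices.

A value of $x^{q_s-q_t}$ determines a dilate of the field $G=\{u\in F:u^{q_s}=u^{q_t}\}$. If $\mu$ is the largest number of elements of $X$ in a dilate of $G$, we get
$$|X|^{m+1}=O(K^{m+1}N\mu^{m+1})$$
along the ultrafilter. This contradicts $c\to0$.
\end{proof}

\begin{corollary}
Given $\epsilon$ and $D$, there is $J$ such that the following holds. Let $A\subset F^*$ have $N\ge2$ elements, with $|A+A|,|AA|\le N^{4/3-\epsilon}$. Let $X$ be $(D,\bq)$-rational, with $\bq$ of length $J$. Let $A'\subset A$ satisfy $|aX\cap A|\ge N^{1/3}$ for all $a\in A'$. Then a dilate of some subfield with at most $q_J$ elements contains $\gtrsim|A'|N^{-1/3+\epsilon/2}$ elements of $A'$.
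\end{corollary}

\begin{proof}
Combine the three lemmas, with $K=N^{1/3-\epsilon}$, $T=N^{1/3}$ and $m=m_0=\lceil 2/\epsilon\rceil$.
\end{proof}

\section{Modified Lewko's inequality}

In this section we describe what happens when the Szemer\'edi--Trotter bound fails for a fairly dense set of points in $F^2$.

A \emph{flag} is a quadruple $(x,y,z,w)\in F^4$ with $y=zx+w$. Its point is $(x,y)$, its line is $(z,w)$, and its slope is $z$. A \emph{$(k,r)$-configuration} is a nonempty set $\Gamma$ of flags in which each point that occurs belongs to at least $k$ flags, and each line that occurs belongs to at least $r$ flags.

When $k,r\ge2$, there are more than $k$ points and more than $r$ lines, and therefore at least $r^2/2$ points. Any subset with at least half the flags of $\Gamma$ contains a $(k/4,r/4)$-configuration: repeatedly discard points and lines having too few flags. We call this \emph{pruning}.

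We use polynomials $R$ over $F$ whose variables come in pairs, called \emph{blocks}. The line blocks $(z_j,w_j)$ carry increasing exponents $u_0<u_1<\cdots$, and the point blocks $(x_i,y_i)$ carry increasing exponents $q_0<q_1<\cdots$. All exponents are powers of $p$. We evaluate $R$ at a flag by setting
$$(z_j,w_j)=(z^{u_j},w^{u_j}),\qquad (x_i,y_i)=(x^{q_i},y^{q_i}).$$
A \emph{relation} on $\Gamma$ is a polynomial vanishing at all its flags. If $R$ has degrees $a_j$ and $b_i$ in the blocks, we call it \emph{$B$-small} when
$$Ba_ju_j\le\min(u_{j+1},ku_0),\qquad Bb_iq_i\le\min(q_{i+1},rq_0),$$
with the first entry of the minimum omitted for the last block of each kind.

Suppose $R$ is $B$-small with $B\ge8$. We restrict $R$ to a line by evaluating the line blocks and setting $y_i=z^{q_i}x_i+w^{q_i}$. The substitution $x_i=\theta^{q_i/q_0}$ keeps the monomials of the restriction distinct, and gives a polynomial in $\theta$ of degree at most $2r/B$. So \emph{either $R$ vanishes at no more than $2r/B$ flags of the line, or its restriction is the zero polynomial in the independent variables $x_i$.} The same holds at a point, with $w_j=y^{u_j}-z_jx^{u_j}$ and $2k/B$.

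By differentiating the restrictions, we see that an $8$-small relation satisfies
\begin{equation}\label{grad}
R_{x_i}+z^{q_i}R_{y_i}=0,\qquad R_{z_j}-x^{u_j}R_{w_j}=0
\end{equation}
at every flag of $\Gamma$.

\begin{lemma}
Let $R_1,\dots,R_m$ be $8$-small. Then $\Gamma$ contains a $(k/4,r/4)$-configuration on which either all the $R_\nu$ vanish, or for some $n$ the polynomials $R_1,\dots,R_{n-1}$ vanish and $R_n$ vanishes nowhere.
\end{lemma}

\begin{proof}
The index of a flag is the least $n$ such that $R_n$ is nonzero there, or $\infty$ if there is none. The index of a point or a line is the least index of its flags. On each line at most $r/4$ flags have a different index from the line, and at each point at most $k/4$ have a different index from the point. Delete these flags, prune, and take a connected component. The index is constant on it.
\end{proof}

\begin{lemma}
Suppose $\Gamma$ has a nonzero $B$-small relation with $m$ blocks, where $B$ and $Q$ are large in terms of $m$. Then some $(ck,cr)$-configuration in $\Gamma$, with $c=c(m)>0$, has a nonzero relation $R$ of the following kind. Each block has either been deleted, or has had its exponent multiplied and its degree bound divided by some $p^e\ge1$. For the surviving blocks, $R_{y_i}$ and $R_{w_j}$ vanish nowhere on the configuration.
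\end{lemma}

\begin{proof}
We treat the blocks one at a time. We carry along a finite family $\mathcal F$ of relations, not all zero, obeying the current degree bounds. For each flag and each surviving block already treated, some member of $\mathcal F$ will have nonzero gradient in that block at that flag.

Let $v$ be the next block. List the Hasse derivatives $\partial^\gamma R$ with respect to $v$, for $R\in\mathcal F$, in order of increasing $\max(\gamma_1,\gamma_2)$, and apply Lemma 2.1. If they all vanish, then the coefficients of each $R$ as a polynomial in $v$ are relations. We replace $\mathcal F$ by these coefficients and delete the block.

Otherwise the first nonvanishing derivative has $p^e\le\max(\gamma_1,\gamma_2)<p^{e+1}$ for some $e\geq0$. Write each $R\in\mathcal F$ as
$$R=\sum_{\gamma\in[0,p^e)^2}v^\gamma R_\gamma(v^{p^e}).$$
The vanishing at a flag of all derivatives with orders in $[0,p^e)^2$ is equivalent to the vanishing of all the $R_\gamma$. We replace $\mathcal F$ by the $R_\gamma$ and multiply the exponent of the block by $p^e$. Both kinds of replacement preserve the property of the earlier blocks.

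By the choice of $e$, at each flag some member of the new family has a nonzero derivative with order in $[0,p)^2$. List these derivatives in order of increasing $\gamma_1+\gamma_2$ and apply Lemma 2.1 again. The first nonvanishing one, $\partial^\gamma R$, has $\gamma\ne0$, say $0<\gamma_1<p$. Then $\partial^{\gamma-(1,0)}R$ is a relation whose gradient in $v$ vanishes nowhere, and we add it to $\mathcal F$.

At the end, a random linear combination of $\mathcal F$ has zero gradient in a given surviving block at a given flag with probability at most $1/Q$. Choose a combination having all these gradients nonzero at half the flags, and prune. Now use \eqref{grad}. Some block survives, since a nonzero constant is not a relation.
\end{proof}

The interpolation and the multiplicity count in the next proof are Lewko's [L]. He keeps the degree below $p$. We allow it to be larger, and examine the factors on which the count then fails.

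\begin{lemma}
There is an absolute $c_0>0$ such that the following holds. If a $(k,r)$-configuration with $k,r\ge1/c_0$ has $L\le c_0k\min(kr,Q)$ lines, then some power $q$ of $p$ satisfies $k\lesssim q\lesssim Q/r$.
\end{lemma}

\begin{proof}
Let $B$ be a large absolute constant, and put $s=\lfloor k/B\rfloor$ and $d=\lceil 2BL/k\rceil$. Since $|\Gamma|\ge rL$, for small $c_0$ we have
$$d^2\le|\Gamma|/B,\qquad d\le kr/B^2,\qquad d<Q.$$
As $(s+1)\binom{d+2}2>L(d+1)$, there is a nonzero $f(x,y,z)$, of degree at most $d$ in $(x,y)$ and at most $s$ in $z$, such that $f(x,zx+w,z)$ is zero identically in $x$ for each line $(z,w)$ of $\Gamma$. Let $f_i$ be its distinct irreducible factors, with corresponding degrees $d_i,s_i$. Assign each line to a factor that vanishes on it in this sense.

Suppose $k_i$ flags at the point $(x_*,y_*)$ are assigned to $f_i$, and put $m_i=(k_i-s_i)_+$. The coefficient of $\theta^j$ in $f_i(x_*+\theta,y_*+z\theta,z)$ has degree at most $s_i+j$ in $z$ and has $k_i$ roots. So over the field $F(z)$ we have
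$$f_i\in\big(y-y_*-z(x-x_*),\ (x-x_*)^{m_i}\big),$$
an ideal of colength $m_i$. For $i\ne j$, B\'ezout's theorem over $F(z)$ bounds the sum of $\min(m_i,m_j)$ over all points by $d_id_j$. At each point, keep only the flags assigned to one factor with largest $m_i$. We lose at most $d^2+|\Gamma|/B$ flags.

Write $f_i$ in the variables $x,z$ and $w=y-zx$. Let $t_i$ be the largest power of $p$ such that $f_i\in F[x^{t_i},z,w]$. If $x$ does not occur, let $t_i$ be any power exceeding $k$. When $t_i\le k/B$, the derivative of $f_i$ with respect to $x^{t_i}$ is nonzero and coprime to $f_i$, and it lies in the ideal above with $(m_i-t_i)_+$ in place of $m_i$. By B\'ezout's theorem again, these factors account for at most $d^2+2|\Gamma|/B$ of the remaining flags.

Delete those flags too, prune, and take a connected component. All its lines belong to one factor $f_i$, with $t=t_i>k/B$. Since $w^t=y^t-z^tx^t$, we can write
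$$f_i=\sum_{b<t}w^bg_b(z,x^t,y^t).$$
Different terms have no monomial in $x,y$ in common. So this expression has degree at most $s$ in $(z,w)$, and degree at most $d/t\le r/B$ in $(x^t,y^t)$. It is a relation with one line block and one point block, and we apply Lemma 2.2 to it.

Both blocks survive. For a relation in the line block alone would be divisible by a different linear form for each of more than $ck$ points, which its degree forbids; the point block alone is excluded in the same way. Let $u\le s$ and $t'\in[t,d]$ be the new exponents. The new degrees are at most $s/u$ and $d/t'$. Put $q=t'/u$.

At a fixed point, the first equation of \eqref{grad} has the form $g(\theta)+\theta^qh(\theta)=0$ in $\theta=z^u$, with $h\ne0$ and $\deg g,\deg h<q$. Hence $k\lesssim q$. On a fixed line, the second equation has the same form in $\theta=x^{t'}$, with $Q/q$ in place of $q$, because $x^u=\theta^{Q/q}$ and $d<Q$. Hence $r\lesssim Q/q$.
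\end{proof}

In the following proposition it is essential that $D$ does not depend on $J$. The first case of the proof uses lacunary equations of the type studied by R\'edei [R]. The second differentiates along lines, in the spirit of the flecnode arguments of [GK].

\begin{proposition}
Let $D=\lceil80/\epsilon\rceil$, let $J\ge1$, and let $N$ be large in terms of $\epsilon$ and $J$. Suppose $Q\ge N^{20J+30}$. Let $\Gamma$ be a $(k,r)$-configuration with $L$ lines, where
$$N^{1/4}\le k\le N^2,\qquad r\ge Q/N^3,\qquad L\le N^{-\epsilon}k\min(kr,Q).$$
Then some set of $\gtrsim k$ slopes of $\Gamma$ is $(D,\bq)$-rational, for a list $\bq$ of length $J$ whose entries are at most $N^{20J+4}$.
\end{proposition}

\begin{proof}
Let $q$ be given by Lemma 2.3, so that $p\le q\le N^4$. Put $M=N^{\epsilon/10}$. Let $B$ be a constant, large in terms of $\epsilon$ and $J$, so that all polynomials below remain small through our boundedly many refinements of $\Gamma$.

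There will be two cases, according to the size of $p$. We first describe what they have in common.

We use point blocks numbered $0,\dots,2J$, with exponents
$$t_0=q,\qquad t_i\in[N^{10i},N^{10i+4}]\quad(1\le i\le 2J),$$
and degree bounds $b_i=\lfloor t_{i+1}/(Bt_i)\rfloor$. Here $t_{2J+1}$ denotes the number $rq/M^2$, which lies between $N^{20J+20}$ and $Q/M$. We use boundedly many line blocks, with degree bounds satisfying
$$Ba_ju_j\le q,\qquad \prod(a_j+1)\ge k/M^3.$$
Such a polynomial has $\gtrsim\prod(a_j+1)^2\prod(b_i+1)^2$ coefficients, and vanishing on a line imposes at most $\prod(b_i+1)$ linear conditions. Since $\prod(b_i+1)\gtrsim r/M^2$ and $L\le k^2r/M^{10}$, a nonzero relation exists.

In both cases we apply Lemma 2.2 to such a relation. We obtain a relation $R$ on a $(k',r')$-configuration with $k'\gtrsim k$ and $r'\gtrapprox r$. This configuration has at least $2Q^2/N^7$ points. We write $q_i$ for the new exponent of the point block numbered $i$, if it survives.

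Substitute $w_j=y_j'-z_jx_j'$ in $R$, where $(x_j',y_j')$ is a new point block with exponent $u_j$. Let $H_\nu$ be the coefficients of the result as a polynomial in the $z_j$. They are not all zero, they involve only point blocks, and they vanish at every point of the configuration. List the exponents of these blocks as $e_0<\dots<e_n$, let $d_l\ge1$ be the corresponding degrees of $R$, and put $e_{n+1}=Qe_0$. Then $2d_le_l\le e_{l+1}$ for all $l$.

Fix $l$. Since $x^Q=x$ on $F$, every block is a coordinatewise power of $(x^{e_{l+1}},y^{e_{l+1}})$. This substitution turns a nonzero $H_\nu$ into a nonzero polynomial in two variables, of degree at most $2Qd_le_l/e_{l+1}$, with at least $2Q^2/N^7$ zeros in $F^2$. Therefore
$$e_{l+1}\le N^7d_le_l .$$
It follows that one of the original point blocks $0,1$ survives. It also follows that if block $i<2J$ survives, then so does one of $i+1,i+2$. So \emph{at least $J$ of the point blocks $0,\dots,2J-1$ survive.} Their exponents are at most $N^{20J+4}$, and $J$ of them will form $\bq$. By \eqref{grad},
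\begin{equation}\label{slope}
z^{q_i}=-R_{x_i}/R_{y_i}
\end{equation}
at every flag. It remains to find a point at which these functions have bounded complexity.

\medskip
\emph{Case 1: $p\le M$.} We use one line block, with exponent $1$ and degree bound $a=\lfloor k/M^3\rfloor$. The $t_i$ must be chosen with care.

Say that a power $t$ of $p$ is \emph{tied} to a set $Z\subset F$ if there are polynomials $g,h$ of degree at most $a$, not both zero, with
$$g(z)+z^th(z)=0$$
for at least a quarter of the $z\in Z$. At each point of $\Gamma$ we proceed as follows. Start with the set $Z$ of its slopes. As long as there is an unmarked $i\in[1,2J]$ for which some $t\in[N^{10i},N^{10i}M^2]$ is tied to $Z$, replace $Z$ by its subset of solutions and mark $i$. The final set $Z$ retains a proportion at least $4^{-2J}$ of the slopes.

We claim that for each $i$ there is a power $t_i\in[N^{10i},N^{10i+4}]$ such that no power in $[t_i,Mt_i]$ is tied to the final $Z$. For unmarked $i$ this is clear. For marked $i$, we have $z^t=\phi(z)$ on all but at most $a$ elements of $Z$, where $\phi$ is a rational function of some degree $e\in[1,a]$.

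If $a<ep^j\le aM^2$, then $\phi^{p^j}$ is not a ratio of polynomials of degree at most $a$. So any nontrivial equation $g+z^{tp^j}h=0$ has at most $3aM^2\le3k/M$ solutions in $Z$, and $tp^j$ is not tied to $Z$. The least such $j$ gives the required $t_i=tp^j$.

There are $\lessapprox1$ possible lists $(t_i)$. Keep the flags with slopes in $Z$ at the points having one such list, chosen so that $\gtrapprox rL$ flags remain. Repeatedly discard points that have less than a quarter of their set $Z$ left, and lines that have less than a quarter of the average number of flags with which we started. We reach a $(k',r')$-configuration as above, in which every point retains at least a quarter of its set $Z$.

On this configuration, take a nonzero relation $R$ of least total degree within our degree bounds. Suppose that $i\ge1$, and that $R$ is a polynomial in $x_i^{p^e},y_i^{p^e}$ with $p^e\le M$. Regard these as a block with exponent $t_ip^e$. At each point, the two partial derivatives in this block are polynomials in $z$ of degree at most $a$. Since $t_ip^e$ is not tied to $Z$, equation \eqref{grad} forces both to vanish. They are therefore relations of lower degree, and so they are zero. Thus $R$ is a polynomial in $x_i^{p^{e+1}},y_i^{p^{e+1}}$.

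Consequently we may take block $i\geq1$ to have exponent greater than $Mt_i$. We now apply Lemma 2.2, and in the notation above we have gained the inequalities
$$Md_le_l\le e_{l+1}\qquad(0\le l\le n).$$

Let $P'$ be the set of points of the configuration at which the gradients of the $H_\nu$ span a space of dimension at least $D$. Over $\overline F$, choose linear combinations $G_1,\dots,G_D$ of the $H_\nu$ whose gradients are independent at every point of $P'$. The monomials having degree less than $e_{l+1}/e_l$ in each variable of block $l$, for all $l$, span all functions on $F^2$. Choose $|P'|$ of them, $\mu_1,\mu_2,\dots$, that form a basis for the functions on $P'$.

The polynomials
$$\mu_hG_1^{\alpha_1}\cdots G_D^{\alpha_D},\qquad 0\le\alpha_1,\dots,\alpha_D<M,$$
are linearly independent. Indeed, suppose that $\sum c_\alpha G^\alpha=0$, with the $c_\alpha$ in the span of the $\mu_h$ and not all zero. Take a nonzero $c_\alpha$ with $|\alpha|$ least, and a point of $P'$ where it does not vanish. The Taylor terms of order $|\alpha|$ at this point give a nontrivial algebraic relation among independent linear forms, which is absurd.

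These polynomials have degree less than $(D+1)e_{l+1}/e_l$ in each variable of block $l$. Hence $|P'|M^D\lesssim Q^2$. Since $M^D\ge N^8$, some point of the configuration is not in $P'$.

At that point the vector $(R_{x_i},R_{y_i})_i$ is, for each slope, a projection of a linear combination of the gradients of the $H_\nu$. So it stays in a fixed space of dimension less than $D$. By \eqref{slope}, each $z^{q_i}$ is a ratio of two linear forms on this space. The slopes at this point form the required set.

\medskip
\emph{Case 2: $p>M$.} Let the $t_i$ be any powers of $p$ in the stated ranges. Put $k_1=\min(k,q)\gtrsim k$. We use a line block for each exponent $p^j<k_1$, with degree bound $a_j=\lfloor\min(p,k_1/p^j)/B\rfloor$. There are at most $D$ of these blocks, and $\prod(a_j+1)\gtrsim k$. Lemma 2.2 does not change the exponents of those that survive, since $a_j<p$.

Fix a surviving point block $i$ and a surviving line block $j$. Define rational functions and vector fields by
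$$\zeta=-R_{x_i}/R_{y_i},\qquad \xi=R_{z_j}/R_{w_j},\qquad \X=\partial_{x_i}+\zeta\partial_{y_i},\qquad \Y=\partial_{z_j}-\xi\partial_{w_j}.$$
Write $\equiv$ for equality at all flags of the configuration.

All functions below have numerators and denominators whose degrees are at most an absolute constant times those of $R$, so they are small. By \eqref{grad}, if such a function $\Phi$ is constant on the flags of each line then $\X\Phi\equiv0$, and if it is constant on the flags at each point then $\Y\Phi\equiv0$. In particular $\Y\xi\equiv0$, and we may apply $\X$ and $\Y$ to any identity written with $\equiv$.

Put $\alpha=\X\xi$ and $\beta=\Y\zeta$. By Lemma 2.1 we may assume, for all the pairs $i,j$ at once, that $\beta$ vanishes either everywhere or nowhere. Suppose it vanishes nowhere, and put $\sigma=\Y\beta/\beta$. We compute
$$\Z:=[\Y,\X]=\beta\partial_{y_i}+\alpha\partial_{w_j},\qquad [\Y,\Z]=(\Y\beta)\partial_{y_i}+(\Y\alpha+\Z\xi)\partial_{w_j}.$$
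Both fields annihilate $R$, because $\X$ and $\Y$ do. Hence $\alpha$ vanishes nowhere, and $[\Y,\Z]=\sigma\Z$. Also $\Z\xi=\Y\alpha-\X\Y\xi\equiv\Y\alpha$.

Comparing coefficients of $\partial_{w_j}$ in $[\Y,\Z]=\sigma\Z$, and then applying the same equation to $\xi$, we find
$$\sigma\alpha\equiv2\Y\alpha,\qquad \Y^2\alpha\equiv\sigma\Y\alpha.$$
Apply $\Y$ to the first identity and use the second. The result is
$$\Y\sigma\equiv\sigma^2/2.$$

Now fix any point of the configuration. Let $\phi$ be the restriction of $\zeta$ to this point, a rational function of the independent variables $z_j$. Under restriction, $\Y$ becomes differentiation in $z_j$, and the identities above become identities of rational functions. So either $\phi'=0$, or $\sigma=\phi''/\phi'$ satisfies $\sigma'=\sigma^2/2$.

All degrees in $z_j$ are less than $p$, so a function with zero derivative is independent of $z_j$. If $\sigma\ne0$ we get in turn
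$$(1/\sigma)'=-\tfrac12,\qquad \sigma=-2/(z_j-c),\qquad \phi'=c_1(z_j-c)^{-2},$$
with $c,c_1$ independent of $z_j$. In every case $\phi$ has degree at most one in $z_j$.

This holds for each $j$, so in lowest terms $\phi$ is a ratio of multilinear polynomials in at most $D$ variables. Its denominator divides the restriction of $R_{y_i}$, and so is nonzero at the flags. By \eqref{slope}, the slopes at our point form the required set, with parameters $v(z)=(z^{p^j})_j$.
\end{proof}

\section{Modified Solymosi's inequality}

In this section we prove the Main Theorem. We take $D$ from Proposition 2.4 and then $J$ from Corollary 1.4. We let $N$ be large in terms of $\epsilon$, and put $K=N^{1/3-\epsilon}$.

\begin{lemma}
Let $A\subset F^*$ have $N$ elements, with $|A+A|,|AA|\le KN$, and suppose $Q\ge N^{20J+30}$. Let $A_1\subset A$ with $|A_1|\ge N/2$. Then there are a number $\tau\gtrapprox N/K$ and a $(D,\bq)$-rational set $X\subset F^*$, with $\bq$ as in Proposition 2.4, such that
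$$|X|\tau\ge2N^{4/3},\qquad |A_1\cap\lambda^{-1}A_1|\ge\tau\quad\text{for all }\lambda\in X.$$
\end{lemma}

\begin{proof}
Write $A(\lambda)=A_1\cap\lambda^{-1}A_1$. We have $\sum|A(\lambda)|=|A_1|^2$ and $\sum|A(\lambda)|^2\ge|A_1|^4/|AA|$. So there is a set $\Lambda$ of $\ell$ slopes, each with $\tau\le|A(\lambda)|<2\tau$, such that
$$\ell\tau^2\gtrapprox N^3/K,\qquad \ell\tau\le N^2.$$
Since $\tau\le N$, both $\tau$ and $\ell$ are $\gtrapprox N/K$. Put
$$\Delta=\frac{\ell\tau^2}{(KN)^2}\gtrapprox N^{3\epsilon}.$$
Over the reals, Solymosi's argument would give $\Delta\lesssim1$.

Let $V=\{(a,\lambda a):\lambda\in\Lambda,\ a\in A(\lambda)\}$, so that $|V+V|\le(KN)^2$. Fix a nontrivial additive character $\psi$ of $F$, and put
$$g_\lambda(w)=\sum_{a\in A(\lambda)}\psi(aw),\qquad \Phi(x,y)=\sum_{(a,b)\in V}\psi(ay-bx)=\sum_{\lambda\in\Lambda}g_\lambda(y-\lambda x).$$
By Plancherel's theorem and Cauchy--Schwarz,
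$$\sum|\Phi|^2\le2Q^2\ell\tau,\qquad \sum|\Phi|^4\ge \frac{Q^2|V|^4}{|V+V|}\ge Q^2\Delta\ell^3\tau^2.$$

Let $h_0=(\Delta\tau)^{1/2}/4$. The points with $|\Phi|<2\ell h_0$ contribute at most half of this lower bound. At any other point, the terms with $|g_\lambda|\ge h_0$ contribute at least half of $|\Phi|$. By dyadic pigeonholing, there are $h\in[h_0,2\tau]$, $k\in[1,\ell]$ and $P\subset F^2$ with
$$|P|(hk)^4\gtrapprox Q^2\Delta\ell^3\tau^2,\qquad hk\gtrapprox\ell h_0,$$
such that each point of $P$ lies on at least $k$ lines $(\lambda,w)$ with $|g_\lambda(w)|\ge h$.

By Plancherel's theorem there are at most $n=2Q\ell\tau/h^2$ such lines. Put $r=|P|k/n$. The last two inequalities give
$$|P|k^4\gtrapprox\Delta\ell n^2,\qquad n\lessapprox\frac{Qk^2}{\Delta\ell}.$$
As $k\le\ell$, it follows that
$$n\lessapprox\Delta^{-1}k\min(kr,Q).$$
In particular $r\ge n/k^2\ge Q/(2\ell\tau)\ge Q/(2N^2)$.

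Also $k\gtrapprox\ell/\tau^{1/2}\gtrapprox N^{1/6}$, so $k\ge2$. Two lines meet at most once, so $|P|k^2\lesssim n^2$, and hence $k^2\gtrapprox\Delta\ell$.

The at least $|P|k=rn$ flags between $P$ and our lines can be pruned to a $(k/4,r/4)$-configuration, and this satisfies the hypotheses of Proposition 2.4. We obtain a $(D,\bq)$-rational set $X\subset\Lambda$ with $|X|\gtrsim k$. Finally,
$$|X|\tau\gtrapprox(\ell\tau^2)^{1/2}\gtrapprox N^{\frac43+\frac\epsilon2}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Main Theorem]
After deleting $0$ and halving $\epsilon$, we may assume that $0\notin A$. Put $N=|A|$ and $C=J(20J+30)$.

We may assume that $F$ is finite. To see this, take the ring generated by $A$. Invert the elements of $A$, their nonzero differences, and every nonzero $a^tb-ab^t$ with $a,b\in A$ and $t\le N^C$. In characteristic zero, also invert the primes up to $N^C$. The quotient by a maximal ideal is a finite field, into which $A$ injects without enlarging its sumset or product set.

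Suppose that the conclusion holds there, with a subfield of $t\le N^C$ elements. Then $F$ has the same positive characteristic as the quotient. The elements of $A$ that land in the dilate satisfy $a^tb=ab^t$ in $F$. So they lie in a dilate of $\{u\in F:u^t=u\}$, as required.

We may also assume that $Q\ge N^{20J+30}$, since otherwise we can take $G=F$. Note that $F$ has $\lessapprox1$ subfields with at most $N^C$ elements, as it has at most one of each size.

Let $A_1\subset A$ be any subset with $|A_1|\ge N/2$, and take $X$ and $\tau$ from Lemma 3.1. Then
$$\sum_{a\in A_1}|aX\cap A|\ge|X|\tau.$$
The terms smaller than $N^{1/3}$ contribute at most $N^{4/3}\le|X|\tau/2$. So at least $\tau/2\gtrapprox N^{2/3+\epsilon}$ elements $a\in A_1$ have $|aX\cap A|\ge N^{1/3}$. By Corollary 1.4, a dilate of a subfield with at most $N^{20J+4}$ elements contains at least $N^{1/3}$ elements of $A_1$.

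Since $A_1$ was arbitrary, half of $A$ is covered by such dilates. Hence there is one subfield $G_0$, with $|G_0|\le N^{20J+4}$, for which
$$A_2=\{a\in A:|aG_0\cap A|\ge N^{1/3}\}$$
has $\gtrapprox N$ elements.

We now apply Corollary 1.4 a second time, with $X=G_0$ and $\bq=(|G_0|,\dots,|G_0|^J)$. Call a dilate of a subfield with at most $N^C$ elements \emph{rich} if it contains at least $N^{2/3}$ elements of $A$. The corollary shows that every subset containing half of $A_2$ meets a rich dilate. So rich dilates cover half of $A_2$.

Distinct dilates $cG$ and $c'G$ of one subfield meet only in $0$, and therefore
\begin{equation}\label{two}
|A\cap cG|\,|A\cap c'G|\le|A+A|\le KN<N^{4/3}.
\end{equation}
Thus each subfield has at most one rich dilate. It follows that $|A\cap cG|\gtrapprox N$ for some $c$ and some subfield $G$ with $|G|\le N^C$.

By \eqref{two}, each other dilate of $G$ contains $\lessapprox K$ elements of $A$. Moreover only $\lessapprox K$ dilates of $G$ meet $A$, because the sets $a(A\cap cG)\subset AA$ are disjoint for $a$ in different dilates. So $|A\setminus cG|\lessapprox K^2=N^{2/3-2\epsilon}$. Increasing $C$ to ensure that $N$ is large completes the proof.
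\end{proof}

\end{document}
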